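\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\E}{\mathbb E}
\newcommand{\zn}[1]{\|#1\|_{\mathbb Z}}
\allowdisplaybreaks

\begin{document}
\title{Weyl Sums with $r(n)$ and $d(n)$ in Intervals Shorter than $x^{1/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate exponential sums over $x<n\le x+H$ weighted by $r(n)$, the number of representations of $n$ as a sum of two squares. After subtracting the major arc approximation, we obtain a power saving for $H\ge x^{1/3-\delta}$, for every $x$ and uniformly over all polynomial phases of a given degree. For the divisor function we prove the same result for linear phases. For these phases it goes below the threshold $x^{1/3+\varepsilon}$ of Matom\"aki, Shao, Tao and Ter\"av\"ainen.

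The main step is a large values estimate for polynomial phases on the lattice points near a parabola. Its proof combines the shearing of a unipotent flow with an induction on scales.
\end{abstract}

\section{Introduction and the main results}

\subsection{Lattice points near a conic}

Let $r(n)$ be the number of integer solutions of $a^2+b^2=n$, and let $d(n)$ be the number of divisors of $n$. Summing either function over $x<n\le x+H$ means counting the lattice points between two conics. The geometry of this region changes at $H=x^{1/3}$. For appreciably larger $H$ its lattice points fall into long arithmetic progressions, whereas for smaller $H$ they are typically isolated. This is the origin of the exponent $1/3$ of Voronoi and Sierpi\'nski. For the unweighted count, van der Corput showed that $1/3$ can be lowered; see \cite{GK,Huxley}.

\subsection{Objects of study and motivation}

We consider the sums
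\[
\sum_{x<n\le x+H}f(n)\,e(P(n)),\qquad f\in\{r,d\},
\]
where $P$ is a real polynomial, and we ask for estimates valid for every $x$ and every $P$ of a given degree. Such estimates are needed for additive problems with all variables in a short interval.

For the coefficients of holomorphic cusp forms and linear $P$, Ernvall-Hyt\"onen and Karppinen \cite{EK} obtained cancellation for $H\ge x^{2/5+\varepsilon}$. The closest earlier result is due to Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite[Theorem 1.1]{MSTT}. They proved that $d(n)$, minus a simple approximant, has a power saving against polynomial phases, and more generally against nilsequences, when $H\ge x^{1/3+\varepsilon}$. They decompose a neighbourhood of the hyperbola into progressions and find cancellation inside these, so that their argument has to stop at $1/3$. Nor is it a matter of inserting the phase into van der Corput's argument, since the coefficients of $P$ are arbitrary. The problem we address is whether the exponent $1/3$ can be lowered for the twisted sums as well.

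\subsection{The results: uniformity below the exponent $1/3$}

Write $g(a,q)=\sum_{m\bmod q}e(am^2/q)$. For $D\ge1$ we use the approximants
\begin{align*}
r_D(n)&=\pi\sum_{q\le D}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\frac{g(a,q)^2}{q^2}\,e\Bigl(-\frac{an}q\Bigr),\\
d_D(n)&=\sum_{q\le D}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\frac{\log n+2\gamma-2\log q}{q}\,e\Bigl(-\frac{an}q\Bigr).
\end{align*}

\begin{theorem}\label{main}
For every $k\ge1$ there are $c,\delta>0$ with the following property. Let $x\ge2$, $D=x^c$ and $x^{1/3-\delta}\le H\le x$. Then
\[
\sum_{x<n\le x+H}\bigl(r(n)-r_D(n)\bigr)\,e(P(n))\ll_k H\,x^{-\delta}
\]
uniformly for all real polynomials $P$ of degree at most $k$, and
\[
\sum_{x<n\le x+H}\bigl(d(n)-d_D(n)\bigr)\,e(\alpha n)\ll_k H\,x^{-\delta}
\]
uniformly for $\alpha\in\mathbb R$.
\end{theorem}

\begin{corollary}\label{threeap}
With the same notation, and for $f\in\{r,d\}$,
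\[
\sum_{\substack{x<n_1,n_2,n_3\le x+H\\ n_1+n_3=2n_2}}
\bigl(f(n_1)f(n_2)f(n_3)-f_D(n_1)f_D(n_2)f_D(n_3)\bigr)\ll H^2x^{-\delta/2}.
\]
\end{corollary}

\subsection{The results: an inequality of Weyl type}

Theorem \ref{main} is deduced from the following statement, which involves no approximant.

\begin{theorem}\label{inverse}
Let $f=r$ and $k\ge1$, or let $f=d$ and $k=1$. For every $\kappa>0$ there is $\delta>0$ such that the following holds for all large integers $x$. If $H\le x^{1/3}$, $P(n)=\sum_{j\le k}\alpha_j(n-x)^j$ and
\[
\Bigl|\sum_{x<n\le x+H}f(n)\,e(P(n))\Bigr|\ge x^{1/3-\delta},
\]
then there is a positive integer $q\le x^\kappa$ with $\zn{q\alpha_j}\le x^{\kappa-j/3}$ for $1\le j\le k$.
\end{theorem}

\subsection{Complements: the method and its limits}

A short arc of the conic is nearly a parabola, and motion along a parabola is a unipotent flow on the space of affine lattices. This is the flow used by Elkies and McMullen \cite{EM}; we let the lattices carry a polynomial phase. Two nearby orbits drift apart along the centralizer of the flow, which is Ratner's shearing principle \cite{Ratner}. We show that the drift makes the associated sums almost orthogonal. Iterating over many scales, we find that very few orbit segments can have a large sum. On the other hand, the conic produces many different segments.

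We also use the conic through five lattice points, in the spirit of \cite{SD,BP}, and the linearization argument of Dani and Margulis \cite{DM}. No equidistribution theorem for unipotent flows is needed.

The exponent $\delta$ is very small and we have not computed it. We do not treat nilsequences. For $d(n)$ we do not treat phases of degree at least two. Our argument does not apply to the divisors of size close to $x^{1/3}$, and we can handle these separately only for linear phases.

\subsection{Notation}

We write $e(t)=e^{2\pi it}$, and $\zn t$ for the distance from $t$ to the nearest integer. The letters $C$ and $c$ denote positive constants depending only on $k$, which may change from one occurrence to the next. They never depend on parameters fixed later in the argument. Implied constants may depend on $k$, $\kappa$, $\varepsilon$ and all the fixed exponents. For a polynomial, $O(\cdot)$ refers to the size of its coefficients.

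\section{Theorems on exponential sums}

The following form of Weyl's inequality can be found in \cite[Section 1.1]{Tao}; it is also the abelian case of the results in \cite{GT}.

\begin{theorem}\label{weyl}
Let $F=\sum F_{\mathbf i}\mathbf m^{\mathbf i}$ be a real polynomial of degree at most $2k$ in $j\le2$ variables. Let $Y\ge2$ and $M_1,\dots,M_j\ge Y^C$. If the mean of $e(F(\mathbf m))$ over $1\le m_i\le M_i$ has modulus at least $1/Y$, then there is $1\le q\le Y^C$ with $\zn{qF_{\mathbf i}}\le Y^C\mathbf M^{-\mathbf i}$ for all $\mathbf i\ne0$.
\end{theorem}

We also need van der Corput's derivative test \cite[Theorem 5.13]{Titchmarsh}.

\begin{theorem}\label{vdc}
If $i\ge2$ and $F$ is real and smooth with $|F^{(i)}|\asymp\lambda$ on $[1,M]$, then
\[
\sum_{m\le M}e(F(m))\ll_i M\lambda^{1/(2^i-2)}+M^{1-2^{2-i}}\lambda^{-1/(2^i-2)}.
\]
\end{theorem}

The next result follows on splitting both variables into residue classes modulo $q$. One uses that the classical bound $O(X^{33/100})$ in the circle and divisor problems holds uniformly for translated lattices; see \cite[Chapter 4]{GK} and \cite{Huxley}, and see \cite[Chapter 1]{Jutila} for the second main term.

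\begin{theorem}\label{rational}
For $(a,q)=1$ and $q\le X^{1/10}$,
\begin{align*}
\sum_{n\le X}r(n)\,e(an/q)&=\pi\,g(a,q)^2q^{-2}X+O(q^2X^{33/100}),\\
\sum_{n\le X}d(n)\,e(an/q)&=q^{-1}X(\log X+2\gamma-1-2\log q)+O(q^2X^{33/100}).
\end{align*}
\end{theorem}

Finally, we use three standard facts about a real polynomial $p$ of bounded degree on an interval $\mathcal I$. Markov's inequality gives $\max|p'|\ll\max|p|/|\mathcal I|$. By Remez's inequality, the set where $|p|\le t\max|p|$ has measure $\ll t^c|\mathcal I|$; this also holds for trigonometric polynomials. If $\mathcal I=[-1,1]$, then the integral of $e(p)$ over any subinterval is $\ll(\max|p'|)^{-c}$.

\section{Lattice points near a parabola}

\subsection{States}

Let $\rho$ be a large integer and put
\[
\eta=\rho^{-1/10},\qquad V=\rho^{1/5},\qquad R=\rho^7 .
\]
In the sequence $R,\ \Omega,\ K,\ L,\ \sigma,\ J$, each term is a sufficiently high integral power of the preceding one. The exponents depend only on $k$ and are fixed in this order. Let $\phi(t)=\max(0,1-|t|)$, and let $\psi$ be a smooth function supported in $[-2,2]$ with $|\psi|\le1$ and $\psi^{(j)}\ll_j\eta^{-j}$.

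We use coordinates $(\xi,\zeta)$ in the plane, and we call $y=\zeta-\xi^2$ the \emph{level} of a point. A \emph{state} $z$ consists of a translate $\Lambda$ of a lattice $\Lambda^0$ of covolume $1$ or $2$, together with the restriction to $\Lambda$ of a function $e(\Phi)$, where $\Phi$ is a real polynomial of degree at most $2k$. Let $\Phi^*$ be the homogeneous part of degree $2k$ of such a $\Phi$. Let $\hgt(z)$ be the reciprocal of the length of a shortest non-zero vector of $\Lambda^0$. A form is \emph{integral} if it has integer coefficients in a basis of $\Lambda^0$. Define
\begin{align*}
I_M(z)&=\frac1M\sum_{v\in\Lambda}\phi(\xi/M)\,\psi(y)\,e(\Phi(v)),\\
\mu(z)&=\sup_{y_0\in\mathbb R}\frac1R\,\#\{v\in\Lambda:|\xi|\le2R,\ |y-y_0|\le3\}.
\end{align*}

Let $G$ be the semidirect product of $\mathrm{SL}_2(\mathbb R)\ltimes\mathbb R^2$ with the space of real polynomials $p$ of degree at most $2k$. It acts on states: an affine map moves the points together with their values, and $p$ multiplies the values by $e(p)$. The maps
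\[
u_t(\xi,\zeta)=(\xi-t,\ \zeta-2t\xi+t^2)
\]
form a unipotent subgroup which preserves levels. A unit disc contains $\ll\hgt(z)$ points of $\Lambda$, and therefore
\begin{equation}\label{muht}
|I_R(z)|\le\mu(z)\ll\frac1R\int_{-3R}^{3R}\hgt(u_tz)\,dt .
\end{equation}

Let $N\subset G$ be generated by the translations in $\zeta$ and the polynomials $p(y)$ with $\deg p\le k$. This nilpotent group commutes with $u_t$ and preserves $\Lambda^0$ and $\mu$. We write the elements of its Lie algebra $\mathfrak n$ as $w=(b,p)$. Then $\exp(tw)$ raises a point of level $y$ by $bt$ and multiplies its value by $e(\int_0^tp(y+bu)\,du)$. Thus
\begin{equation}\label{lip}
I_R(\exp(w)z)-I_R(z)\ll\eta^{-1}|w|\,\mu(z)\qquad(w\in\mathfrak n,\ |w|\le1),
\end{equation}
where $|w|$ is the Euclidean norm of the coefficients. Constant polynomials are central and act by scalars. We let $\bar w$ denote $w$ with the constant term of $p$ deleted. The coefficient of $y^k$ defines a homomorphism $\operatorname{top}\colon N\to\mathbb R$, and $\mathfrak n_0$ denotes the Lie algebra of its kernel.

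We call $z$ \emph{regular} if $\hgt(z)\le R$, $\mu(z)\le V$, and
\begin{equation}\label{reg}
\frac1L\int_0^L\bigl|I_R(\exp(tw)\,n\,z)\bigr|\,dt\le\frac1\rho
\end{equation}
for all $w\in\mathfrak n_0$ with $|\bar w|=1$ and all $n\in N$ with $|\operatorname{top}n|\le\Omega$.

\subsection{A criterion for regularity}

\begin{proposition}\label{criterion}
A state with $\mu(z)\le V$ is regular if it satisfies the following conditions.
\begin{enumerate}
\item[\rm(A)] $\hgt(u_tz)\le R^{2/3}$ for $|t|\le3R$.
\item[\rm(B)] $|h_\xi|\ge R^{-1}(1+|h|)^{-2}$ for all $h=(h_\xi,h_\zeta)\in\Lambda^0$ with $0<|h|\le\sigma$.
\item[\rm(C)] There is no $1\le q\le K$ for which $q(\Phi^*-E)$ is integral for a form
\[
E=\beta\xi^{2k}+\beta'\xi^{2k-1}\zeta+E',
\]
where $|\beta|,|\beta'|\le K$, the coefficients of $E'$ are at most $L^{-1/2}$ in modulus, and $\beta'=0$ if $k\ge2$.
\end{enumerate}
\end{proposition}

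In the next two lemmas we assume (A) and (B). In particular, $\Lambda^0$ has a basis of vectors of length $\ll R$.

\begin{lemma}\label{forms}
There is $C_0=C_0(k)$ with the following property. Let $R\le Y\le L$, and let $F$ be a form of degree $1\le j\le2k$ such that $qF$ is integral for some $1\le q\le Y$. If $F=\beta\xi^j+O(Y^{-C_0})$ with $|\beta|\le Y$, then $F=0$.
\end{lemma}

\paragraph{Proof.} If $F\ne0$, then integrality gives $|\beta|\ge Y^{-C}$. Differentiate $qF$ a total of $j-1$ times along a basis vector, whose $\xi$-coordinate is at least $R^{-C}$ in modulus by (B). This gives an integral linear form $\beta_1\xi+O(Y^{C-C_0})$ with $Y^{-C}\le|\beta_1|\le Y^C$. It vanishes at a lattice vector $h$ with $0<|h|\le Y^C$, and then $|h_\xi|\le Y^{C-C_0}$. For large $C_0$ this contradicts (B).

\begin{lemma}\label{five}
There is $C_1=C_1(k)$ such that at most four points of $\Lambda$ with $|\xi|\le R$ have their levels in any given interval of length $R^{-C_1}$.
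\end{lemma}

\paragraph{Proof.} Suppose that there are five. After a translation in $\zeta$, their levels are $O(R^{-C_1})$. By (A), their $\xi$-coordinates are $R^{-3}$-separated. Some non-zero polynomial $F$ of degree at most two vanishes at these points and has integer coefficients of size $\le R^C$ in lattice coordinates based at one of them. The quartic $F(\xi,\xi^2)$ is $O(R^{C-C_1})$ at five separated points. By interpolation,
\[
F=\beta(\zeta-\xi^2)+O(R^{C-C_1}),\qquad|\beta|\le R^C .
\]
By Lemma \ref{forms} the quadratic part of $F$ vanishes. Hence $\beta\ll R^{C-C_1}$, all the coefficients of $F$ are tiny, and $F=0$. This is a contradiction.

\paragraph{Proof of Proposition \ref{criterion}.} Replace $z$ by $nz$. This leaves $\Lambda^0$ and $\mu$ unchanged and alters $\Phi^*$ by $O(\Omega)\xi^{2k}$. We may suppose that $w=\bar w=(b,p)$. There are two cases.

\emph{The case $|b|\le1/\Omega$.} Now $p$ is non-constant and has norm $\asymp1$. Split $[0,L]$ into intervals of length $T\asymp\Omega^{1/3}$. Replacing $z$ by $\exp(t_0w)z$, it suffices to treat $[0,T]$. There
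\[
I_R(\exp(tw)z)=\frac1R\sum_v\phi(\xi/R)\,\psi(y)\,e\bigl(\Phi(v)+tp(y)\bigr)+O(V\eta^{-1}\Omega^{-1/3}).
\]
For each $y$, the set of $y'\in[-2,2]$ with $|p(y')-p(y)|\le T^{-1/2}$ consists of $O(1)$ intervals of length $\ll T^{-c}$. By Lemma \ref{five} it accounts for $O(1)$ terms. The mean square of the main term over $[0,T]$ is therefore $\ll V/R+V^2T^{-1/2}$, and \eqref{reg} follows.

\emph{The case $|b|>1/\Omega$.} Let $p_1(y)=b^{-1}\int_0^yp$, which has degree at most $k$ and coefficients $O(\Omega)$. Put $\psi_1=\psi\,e(p_1)$, $\Phi_1=\Phi-p_1(y)$ and $L'=|b|L$. Then
\[
I_R(\exp(tw)z)=\frac1R\sum_v\phi(\xi/R)\,\psi_1(y+bt)\,e(\Phi_1(v)).
\]
Suppose that \eqref{reg} fails, and expand the mean square as a sum over pairs $v$, $v+h$. The difference of their levels is $h_\zeta-2\xi h_\xi-h_\xi^2$, which is independent of $\zeta$. The ends of the range contribute $O(V^2R^2/L')$. We obtain
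\begin{equation}\label{pairs}
\rho^{-2}\ll\frac1{L'R^2}\sum_{\substack{h\in\Lambda^0\\|h|\ll R^2}}\ \Bigl|\sum_{\substack{v\in\Lambda\\ \zeta\in\mathcal I}}W_h(\xi)\,e\bigl(\Phi_1(v+h)-\Phi_1(v)\bigr)\Bigr|.
\end{equation}
Here $\mathcal I$ has length $L'$, and $W_h$ is bounded and has Lipschitz constant $\le\Omega^C$. It vanishes unless both points have $|\xi|\le R$ and their levels differ by at most $4$.

On a non-vertical line the level is a quadratic in $\xi$ with leading coefficient $-1$. So for given $v$, the admissible points $v+h$ on any one line have their $\xi$-coordinates in $O(1)$ unit intervals, and by (A) their number is $\ll R^{2/3}$. The vectors $h$ on a single line through the origin thus contribute $\ll VR^{-1/3}=o(\rho^{-2})$ to \eqref{pairs}. It follows that there are linearly independent $h$ and $h'$ whose inner sums are at least $L'R^{-C}$ in modulus.

Use the coordinates $(\xi,\zeta/L')$. By (B), the shortest vector of $\Lambda^0$ now has length $\gg R^{-1}L'^{-2/3}$, so a reduced basis has lengths $\ll RL'^{-1/3}$. Tile $\Lambda$ by boxes in this basis with both sides $\asymp\Omega^{-C}$, small enough for the weight to be essentially constant on each. On some box the mean of the exponential is at least $R^{-C}$ in modulus. The part of degree $2k-1$ of the phase is the directional derivative $\partial_h\Phi_1^*$. Theorem \ref{weyl} gives, for the original form $\Phi^*$,
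\begin{equation}\label{deriv}
\partial_h\Phi^*=F_h+\beta_h\xi^{2k-1}+O(\Omega^C/L),\qquad|\beta_h|\le\Omega^C,
\end{equation}
where $qF_h$ is integral for some $q\le R^C$. The same holds for $h'$.

Let $\ell$ be the linear form with $\ell(h)=\beta_h$ and $\ell(h')=\beta_{h'}$. By Euler's identity in the basis $h,h'$, the form $2k\Phi^*$ equals $\xi^{2k-1}\ell+O(\Omega^C/L)$ up to a rational form of denominator $\le R^C$. For $k=1$ this contradicts (C). For $k\ge2$, \eqref{deriv} also gives
\[
\partial_{h'}F_h-\partial_hF_{h'}=(2k-1)(\beta_{h'}h_\xi-\beta_hh'_\xi)\,\xi^{2k-2}+O(\Omega^C/L).
\]
The left side vanishes by Lemma \ref{forms}. Hence the $\zeta$-coefficient of $\ell$, which is $(\beta_{h'}h_\xi-\beta_hh'_\xi)/\det(h,h')$, is $O(\Omega^C/L)$. Again this contradicts (C).

\section{A large values estimate}

\subsection{Statement of the estimate}

Since $\phi$ is piecewise linear, for integers $M'\mid M$ we have
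\begin{equation}\label{refine}
I_M(z)=\E_t\,I_{M'}(u_tz),
\end{equation}
where $\E_t$ is the average over the multiples $t$ of $M'$ with weights $(M'/M)\,\phi(t/M)$. These averages are consistent under composition. Put $J_l=\rho^l$, and write $J=J_{l_1}$. Define $\mathcal D_7(z)=0$ if $z$ is regular and $\mathcal D_7(z)=\mu(z)$ otherwise. For $l>7$ let $\mathcal D_l(z)=\E_t\,\mathcal D_7(u_tz)$, with $M=J_l$ and $M'=R$. Then
\begin{equation}\label{size}
|I_{J_l}(nz)|\le\E_t\,\mu(u_tz)\le V+\mathcal D_l(z)\qquad(n\in N).
\end{equation}

Let $\mathfrak g$ be the Lie algebra of $G$, write $u_t=\exp(tX)$, and put $\mathfrak c=\ker\operatorname{ad}X$. We have
\begin{equation}\label{kernel}
\mathfrak c=\mathbb RX\oplus\mathfrak n,\qquad \mathfrak c\cap[X,\mathfrak g]\subseteq\mathfrak n_0 .
\end{equation}
For affine vector fields this follows from
\begin{multline*}
\bigl[\partial_\xi+2\xi\partial_\zeta,\ (a_0+a_1\xi+a_2\zeta)\partial_\xi+(b_0+b_1\xi-a_1\zeta)\partial_\zeta\bigr]\\
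=(a_1+2a_2\xi)\partial_\xi+(b_1-2a_0-4a_1\xi-2a_2\zeta)\partial_\zeta .
\end{multline*}
On polynomials, $\operatorname{ad}X$ is, up to sign, differentiation in $\xi$ at fixed $y$. If $\deg p=k$, then every polynomial $\xi p(y)+p_1(y)$ has degree greater than $2k$, so $p(y)$ is not in the image.

By \eqref{kernel} we may fix a linear projection $w\mapsto\chi(w)X+\nu(w)$ of $\mathfrak g$ onto $\mathfrak c$, with $\nu(w)\in\mathfrak n$, which maps $[X,\mathfrak g]$ into $\mathfrak n_0$. Let $\Delta$ be the automorphism of $G$ which conjugates affine maps by $(\xi,\zeta)\mapsto(\sigma^{1/2}\xi,\sigma\zeta)$ and sends $p$ to $\sigma^kp(\sigma^{-1/2}\xi,\sigma^{-1}\zeta)$. Put
\[
\|w\|=|\Delta^{-1}w|+|\chi(w)|,\qquad \|w\|_M=\max_{|t|\le M}\|\Ad(u_t)w\| .
\]
Note that $|w|\ge\sigma\|w\|$ on $\mathfrak n_0$. Fix a small constant $c_0>0$. We say that $z$ and $z'$ are \emph{$M$-close} if $z'=\exp(w)z$ with $\|w\|_M\le c_0$. A set of states is \emph{$M$-separated} if no two of its members are $M$-close.

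\begin{proposition}\label{large}
A $J$-separated set of states, all of which satisfy
\[
|I_J(z)|\ge(l_1+1)/V+3\mathcal D_{l_1}(z),
\]
has at most $J^{1/10}$ elements.
\end{proposition}

\subsection{The proof}

We use three more large integers $m$, $l_0$ and $p$. They are chosen in this order, after $\sigma$ and before $l_1$. All scales $J_l$ below have $l_0\le l\le l_1$.

\subsubsection{Shearing}

The vector $w(t)=\Ad(u_t)w$ is a polynomial in $t$ of degree at most $4k$, with derivative $[X,w(t)]$. By Markov's inequality,
\begin{equation}\label{near}
w(t)=\chi(w)X+\nu(w(t))+O(\sigma^C\|w\|_{J_l}/J_l)\qquad(|t|\le2J_l).
\end{equation}
Put $n_w(t)=\exp\nu(w(t))$. This is a polynomial curve in $N$ on which $\operatorname{top}$ is constant. The elements of $\mathfrak c$ are nilpotent, so for $\|w\|_{J_l}\le\sigma$ we get
\begin{equation}\label{shear}
u_t\exp(w)u_{-t}=g_t\,u_{\chi(w)}\,n_w(t)\qquad(|t|\le2J_l),
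\end{equation}
with $g_t$ within $\sigma^C/J_l$ of the identity.

If $\|w\|_{J_l},\|w'\|_{J_l}\le c_0$, then
\begin{equation}\label{bch}
\exp(w)\exp(-w')=\exp(w''),\qquad\|w''\|_{J_l}\ll\|w-w'\|_{J_l}.
\end{equation}
For the first part of the norm, apply the Baker--Campbell--Hausdorff formula after $\Delta^{-1}\Ad(u_t)$. For the second, use \eqref{near} and the fact that $\chi$ vanishes on $[\mathfrak c,\mathfrak c]$.

Polynomial extrapolation from an interval of length $J_{l-m}$ to one of length $O(J_l)$ loses a factor $O(\rho^{4km})$. Together with \eqref{bch}, this gives a packing bound: if the $z_i$ are $J_l$-separated, $|t|\le J_l$, and all the $u_tz_i$ are $J_{l-m}$-close to one state, then
\begin{equation}\label{packing}
\#\{i\}\ll\rho^{Cm}.
\end{equation}

\subsubsection{The size function}

Let $\mathcal U=\exp\{w\in\mathfrak n:\|w\|\le\rho^{4k+1}\}$ and $B_l=\mathcal U^{\,l_1-l+1}$. As $N$ is nilpotent, these are semialgebraic sets of bounded complexity, contained in $\exp\{\|w\|\le\rho^C\}$ for large $\rho$. In particular $|\operatorname{top}|\le\rho^C\le\Omega$ on $B_0$.

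For a state $z$, let $g_{l,z}(n)$ vanish for $n\notin B_l$. For $n\in B_l$, let it have the same argument as $I_{J_l}(nz)$, and modulus
\[
|g_{l,z}(n)|=\max\bigl(0,\ |I_{J_l}(nz)|-l/V-3\mathcal D_l(z)\bigr).
\]
Put $\theta_l(z)=\|g_{l,z}\|_{L^2(N)}$. By \eqref{size} we have $|g_{l,z}|\le V$ and $\theta_l(z)\le\sigma^C$, and $\theta_l(z)>0$ implies $\mathcal D_l(z)\le V$. By \eqref{refine} and convexity, for $l'<l$,
\begin{equation}\label{convex}
\theta_l(z)\le\E_t\,\theta_{l'}(u_tz),\qquad
\operatorname{meas}\{g_{l,z}\ne0\}^{1/2}\le V\,\E_t\,\theta_{l'}(u_tz).
\end{equation}
The second inequality holds because the threshold $l/V$ exceeds $l'/V$ by at least $1/V$.

\begin{lemma}\label{curve}
Let $\gamma\colon[-1,1]\to B_0$ be a polynomial curve of degree at most $C$. Suppose that $w=\gamma'\gamma^{-1}$ takes values in $\mathfrak n_0$ and that $\sigma^{1/2}\le\max|w|\le\sigma^C$. Then, for the average with $M=J_l$ and $M'=J_{l-m}$,
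\[
\E_t\,g_{l,z}(\gamma(t/J_l))\ll1/\rho .
\]
\end{lemma}

\paragraph{Proof.} We may assume that $\mathcal D_l(z)\le V$. The condition $\gamma(\tau)\in B_l$ defines $O(1)$ intervals. Apart from this cutoff, $g_{l,z}$ has Lipschitz constant $\ll V/\eta$ under left translations, by \eqref{lip}. For large $m$ we may therefore replace the average by $\int\phi(\tau)g_{l,z}(\gamma(\tau))\,d\tau$. Let $S=\max|\bar w|$, and let $c_1>0$ be small.

Suppose first that $S\le\sigma^{c_1}$. Write $\gamma$ as the product of a curve of speed at most $S$ and a central factor $e(\varphi(\tau))$. Here $\varphi$ is a polynomial with $\max|\varphi'|\gg\sigma^{1/2}$. The integrand is $e(\varphi)$ times a function of total variation $\ll\sigma^{c_1}V/\eta$. Integrating by parts, the integral is $\ll\sigma^{c_1-c}V/\eta\ll1/\rho$.

Now let $S>\sigma^{c_1}$. By definition, $|g_{l,z}(n)|$ is bounded by an average of $|I_R(nz')|$ over regular states $z'$, so it suffices to bound $\int|I_R(\gamma(\tau)z')|\,d\tau$ for one such state. The set where $|\bar w|\le S^{3/4}$ has measure $\ll S^{-c}$. Cover the rest, up to measure $O(LS^{-3/4})$, by disjoint intervals $[\tau_0,\tau_0+L/|\bar w(\tau_0)|]$ with $|\bar w(\tau_0)|\ge S^{3/4}$. Rescale such an interval to $[0,L]$. By Markov's inequality, the logarithmic derivative becomes $w_0+O(LS^{-1/2})$ modulo the centre, where $w_0$ is fixed and $|\bar w_0|=1$. Thus, modulo the centre, $\gamma$ differs from $\exp(tw_0)\gamma(\tau_0)$ by a left factor within $L^CS^{-1/2}$ of the identity. The claim follows from \eqref{reg} and \eqref{lip}.

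\subsubsection{Almost orthogonality}

For $l\ge l_0+m$ put $M_l(z)=(\E_t\,\theta_{l-m}(u_tz)^4)^{1/4}$. The next lemma says that orbits can branch very little at a scale where the size function does not drop.

\begin{lemma}\label{branch}
Let $z_1,\dots,z_h$ be $J_l$-separated. Suppose that, for some $|t_0|\le J_l$, the states $u_{t_0}z_i$ are all $J_{l-1}$-close to one state. Suppose also that
\[
0<\theta\le\theta_l(z_i)\le2\theta,\qquad M_l(z_i)\le M:=2\rho^{1/100}\theta .
\]
Then $h\ll\rho^{1/20}$.
\end{lemma}

\paragraph{Proof.} We have $z_i=\exp(w_i)z$ for one state $z$, where $\|w_i\|_{J_l}\ll\rho^{4k}$ and $|\chi(w_i)|\le c_0$. Put $n_i=n_{w_i}$, so that $n_i(t)\in\mathcal U$. Split the indices into $O(1)$ groups. By \eqref{bch} we can arrange that, within a group, $\exp(w_i)\exp(-w_j)=\exp(w_{ij})$ with $\|w_{ij}(t_0)\|_{J_{l-1}}\le c_0/10$. It is enough to derive a contradiction from a single group with $h=\lceil\rho^{1/20}\rceil$ members.

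\emph{The off-diagonal terms.} Let $i\ne j$ and $d(t)=n_i(t)n_j(t)^{-1}$. By separation, $\|w_{ij}(t)\|>c_0$ for some $|t|\le J_l$. By \eqref{near} and \eqref{shear}, $\log d$ is small at $t_0$ and varies by at least $c_0/2$ in the norm $\|\cdot\|$. For $n\in B_l$, the map $\Ad(n)$ distorts this norm on $\mathfrak n$ by a factor at most $\rho^C$. So the logarithmic derivative of $\gamma(\tau)=n\,d(J_l\tau)$ lies in $\mathfrak n_0$, and somewhere it has Euclidean norm at least $\sigma\rho^{-C}\ge\sigma^{1/2}$. Write $g_i=g_{l,z_i}$. Lemma \ref{curve} and \eqref{convex} give
\begin{equation}\label{gram}
\E_t\int_Ng_i(n\,n_i(t)^{-1})\,\overline{g_j(n\,n_j(t)^{-1})}\,dn
\ll\rho^{-1}\|g_i\|_{L^1}\ll\rho^{-1}VM\theta .
\end{equation}

\emph{A common approximation.} For each $t$ in the average, choose an index $j=j(t)$ which minimizes $\mathcal D_{l-m}(u_tz_j)$, and put
\[
F_t(n)=g_{l-m,u_tz_j}\bigl(n\,n_j(t)^{-1}\bigr).
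\]
Then
\[
\E_t\|F_t\|_2^2\le\Bigl(\sum_iM_l(z_i)^4\Bigr)^{1/2}\le h^{1/2}M^2 .
\]
We claim that, for all $i$ and all $n\in B_l$,
\begin{equation}\label{common}
\bigl|I_{J_{l-m}}(nu_tz_i)-F_t(n\,n_i(t))\bigr|\le l/V+3\mathcal D_{l-m}(u_tz_i).
\end{equation}
If $\mathcal D_{l-m}(u_tz_i)>V$, this follows from \eqref{size} and $|F_t|\le V$. Otherwise let $|t'-t|\le J_{l-m}$. By \eqref{shear}, the state $nu_{t'}z_i$ is obtained from $n\,n_i(t)n_j(t)^{-1}u_{t'}z_j$ by a shift $u_\tau$ with $|\tau|\le2c_0$, followed by an element within $\sigma^C(\rho^{-m}+J_l^{-1})$ of the identity. For large $m$ and $l_0$, this changes $I_R$ by $O(\mu(u_{t'}z_i)/R)$. Averaging over $t'$ gives
\[
I_{J_{l-m}}(nu_tz_i)=I_{J_{l-m}}\bigl(n\,n_i(t)n_j(t)^{-1}u_tz_j\bigr)+O(V/R).
\]
Since $n\,n_i(t)n_j(t)^{-1}\in B_{l-m}$, the choice of $j$ now gives \eqref{common}.

\emph{Conclusion.} Average \eqref{common} over $t$. The right side becomes exactly the threshold in the definition of $g_i$, and therefore
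\[
|g_i(n)|^2\le\Re\Bigl(\overline{g_i(n)}\;\E_t\,F_t(n\,n_i(t))\Bigr).
\]
Integrate over $N$, sum over $i$, and apply the Cauchy--Schwarz inequality. With \eqref{gram} we get
\begin{align*}
h^2\theta^4&\le\E_t\|F_t\|_2^2\cdot\E_t\Bigl\|\sum_ig_i\bigl(\,\cdot\,n_i(t)^{-1}\bigr)\Bigr\|_2^2\\
&\ll h^{1/2}M^2\bigl(h\theta^2+h^2\rho^{-1}VM\theta\bigr).
\end{align*}
This says that $1\ll h^{-1/2}\rho^{1/50}+h^{1/2}\rho^{-77/100}$, which is false for large $\rho$.

\subsubsection{The induction on scales}

Let $\Sigma_l$ be the supremum of $\sum_{z\in\mathcal S}\theta_l(z)^p$ over all $J_l$-separated sets $\mathcal S$ with at most $J$ elements. We claim that
\begin{equation}\label{rec}
\Sigma_l\le1+\Sigma_{l-m}+\rho^{1/19}\,\Sigma_{l-1}\qquad(l_0+m\le l\le l_1).
\end{equation}
We shall use the fact that a graph of maximal degree $h$ can be coloured with $h+1$ colours.

The states with $\theta_l(z)\le1/J$ contribute at most $1$. Next consider those with $M_l(z)>\rho^{1/100}\theta_l(z)$. For them,
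\[
\theta_l(z)^p\le\rho^{-p/100}\,\E_t\,\theta_{l-m}(u_tz)^p .
\]
For fixed $t$, the states $u_tz$ split into $O(\rho^{Cm})$ sets which are $J_{l-m}$-separated, by \eqref{packing}. If $p$ is large, the total contribution is at most $\Sigma_{l-m}$.

Divide the remaining states into $O(\log\rho)$ classes according to the dyadic size of $\theta_l$, and use $\theta_l(z)^p\le\E_t\,\theta_{l-1}(u_tz)^p$. For a fixed class and fixed $t$, Lemma \ref{branch} shows that the states $u_tz$ split into $O(\rho^{1/20})$ sets which are $J_{l-1}$-separated. This proves \eqref{rec}.

To start the induction, note that $\theta_l(z)>0$ forces some $u_tz$ with $|t|\le J_l$ to be regular, so that $\hgt(z)\ll J_lR$. Such a state is described by a basis, a base point and a polynomial, all of size at most $J_l^C$, since $\Phi$ may be reduced modulo polynomials with integer coefficients in lattice coordinates. A $J_l$-separated set therefore contains at most $J_l^C$ such states, and $\Sigma_l\le J_l^C\sigma^{Cp}$. We use this for $l_0\le l<l_0+m$ and iterate \eqref{rec}. If $l_1$ is large enough, the result is $\Sigma_{l_1}\le J^{1/15}$.

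Finally, let $z$ be as in Proposition \ref{large}. Then $\mathcal D_{l_1}(z)\le V$, and \eqref{lip} shows that $|g_{l_1,z}|\ge1/(2V)$ on the ball of radius $1/\rho$ about the identity. Hence $\theta_{l_1}(z)\ge\rho^{-C}$. We may assume that $J^{1/15}\rho^{Cp}<J^{1/10}$, and the proposition follows.

\section{Proof of Theorem \ref{inverse}}

Put $U=x^{1/3}$. The main part of the proof concerns the leading coefficient.

\begin{proposition}\label{leading}
Let $f$, $k$, $H$ and $P$ be as in Theorem \ref{inverse}, and let $0<\kappa<1/100$. Suppose that $\zn{q\alpha_k}>x^\kappa U^{-k}$ for all $1\le q\le x^\kappa$. Then, for some $\delta=\delta(k,\kappa)>0$,
\[
\sum_{x<n\le x+H}f(n)\,e(P(n))\ll Ux^{-\delta}.
\]
\end{proposition}

Choose $\rho$ so that $J\asymp x^{\kappa/2}$, and write $\alpha=\alpha_k$. Smoothing the ends of the interval costs $O(\eta Ux^\varepsilon)$. It is therefore enough to show that
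\begin{equation}\label{smooth}
\sum_nf(n)\,\psi\Bigl(-\epsilon\,\frac{n-x}U\Bigr)e(P(n))\ll\eta U ,
\end{equation}
where $\epsilon=1$ for $f=r$ and $\epsilon=-1$ for $f=d$.

\subsection{From the conic to the parabola}

Let $Q(a,b)$ be $a^2+b^2$ or $ab$, respectively. Write $Q=X_2^2+\epsilon X_1^2$, with $(X_1,X_2)=(a,b)$ or $(X_1,X_2)=(\frac{a-b}2,\frac{a+b}2)$. Rotate these coordinates through the Euclidean or hyperbolic angle $\vartheta=s/U$, and in the rotated coordinates put
\[
X_1=U^{1/2}\xi,\qquad X_2=U^{3/2}-\tfrac12\epsilon\,U^{-1/2}\zeta .
\]
Then $(Q-x)/U=-\epsilon y+\zeta^2/(4U^2)$. The lattice $\mathbb Z^2$, with the phase $P(Q(a,b))$, becomes a state $z_s$ with $\Phi^*=\alpha Q^k$. For $|t|\le2J$, Taylor's formula shows that $u_tz_s$ is the image of $z_{s+t}$ under an affine map within $1/U$ of the identity.

For the circle, $s$ runs over $\mathbb R/2\pi U\mathbb Z$. For the hyperbola, $s$ runs over the interval on which $x^{1/2}e^{-|\vartheta|}\ge U\sigma^2$; enlarging this interval by $O(J)$ affects nothing below. The left side of \eqref{smooth} equals
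\begin{equation}\label{integral}
\int I_J(z_s)\,ds+O(J^2)
\end{equation}
for the circle. For the hyperbola we must add the terms with $\min(a,b)\le U\sigma^2$, which are treated in Section \ref{ends}.

\begin{lemma}\label{vectors}
Let $Y\ll\sigma$, and let $\mathcal I$ be an interval of length at least $U^{-1/2}$. The set of $s$ for which the lattice of $z_s$ has a non-zero vector $h$ with $|h|\le Y$ and $h_\xi\in\mathcal I$ has measure $\ll x^\varepsilon UY|\mathcal I|$.
\end{lemma}

\paragraph{Proof.} On the hyperbola, the non-zero vectors with $Q(h)=0$ have length $\gg\sigma^2$ in our range of $s$. So $Q(h)$ is a non-zero integer in both cases. From $Q(h)=\epsilon Uh_\xi^2+h_\zeta^2/(4U)$ we see that $|Q(h)|^{1/2}$ lies in an interval of length $\ll U^{1/2}|\mathcal I|$. For fixed $h$, the number $|h_\zeta|$ is $2(U|Q(h)|)^{1/2}$ times the modulus of the sine, or the hyperbolic sine, of $\vartheta-\vartheta_h$ for some $\vartheta_h$. Thus $h$ accounts for a set of $s$ of measure $\ll Y(U/|Q(h)|)^{1/2}$. Sum over $h$, using the divisor bound.

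\bigskip
The same proof shows that $\hgt(z_s)\ll U^{1/2}$. By Lemma \ref{vectors} and \eqref{muht},
\begin{equation}\label{moment}
\int\hgt(z_s)^2\,ds\ll x^\varepsilon U,\qquad\int\mu(u_tz_s)^2\,ds\ll x^\varepsilon U\quad(|t|\le J).
\end{equation}

\subsection{Most states are regular}

\begin{lemma}\label{most}
For fixed $|t|\le J$, the set of $s$ for which $u_tz_s$ is not regular has measure $\ll x^\varepsilon U/V^2$.
\end{lemma}

\paragraph{Proof.} We use Proposition \ref{criterion}. The condition $\mu\le V$ is covered by \eqref{moment}. If $u_tz_s$ violates (A), (B) or (C), then so does $z_{s+t}$, with the constants changed by a factor of at most $2$. This factor affects none of the estimates, so we suppress it and consider $z_s$. By Lemma \ref{vectors}, condition (A) fails on a set of measure $\ll x^\varepsilon UR^{-1/3}$, and (B) fails on a set of measure $\ll x^\varepsilon U/R$.

It remains to consider (C). If it fails, then it does so for a form
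\[
E=\alpha Q^k-F/q,\qquad F\in\mathbb Z[a,b],\quad q\le K .
\]
We regard $E$ as a fixed form whose coefficients in $(\xi,\zeta)$ depend on $s$. The form $F$ is not a multiple of $Q^k$. Otherwise $E=\lambda Q^k$ with $|\lambda|U^k\ll K$, contrary to the hypothesis on $\alpha$.

\emph{The case $k\ge2$.} Here we are on the circle. Let $\omega_E(s)$ be the largest modulus of a coefficient of $E$, where the coefficient of $\xi^{2k}$ is divided by $2K$ and the others are multiplied by $L^{1/2}$. The coefficients are trigonometric polynomials in $\vartheta$. Let $\mathcal B$ be the set where (A) and (B) hold but (C) fails.

Take $s\in\mathcal B$ and a corresponding $E$, so that $\omega_E(s)\le1$. Let $\mathcal A$ be the component of $\{\omega_E\le K\}$ containing $s$. If $s'\in\mathcal A\cap\mathcal B$ corresponds to $E_1$, then Lemma \ref{forms}, applied at $s'$ to the rational form $E-E_1$, gives $E_1=E$. Hence $\omega_E\le1$ on $\mathcal A\cap\mathcal B$.

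The arc $\mathcal A$ is not the whole circle. Indeed, the coefficient of $\xi^{2k-1}\zeta$ has size $\asymp U^{k-1}/q$ times the angular derivative of $F$ on the unit circle. This derivative is a non-zero integral form, so it is somewhere $\gg1$. Thus $\omega_E$ takes the value $K$ on $\mathcal A$, and Remez's inequality gives $|\mathcal A\cap\mathcal B|\ll K^{-c}|\mathcal A|$. Choosing among these arcs a cover of $\mathcal B$ of multiplicity at most two, we find that $|\mathcal B|\ll K^{-c}U$.

\emph{The case $k=1$.} Write $E=\lambda Q+E_0$, where $E_0$ has trace zero with respect to $Q$. Then $\lambda\in\alpha+(2q)^{-1}\mathbb Z$, and $2qE_0$ is a non-zero integral form, equal to $A(a^2-b^2)+2Bab$ or to $Aa^2+Bb^2$. Take determinants in the coordinates $X_1,X_2$. The bounds in (C) give
\[
|\lambda|\ll UL^{-1/2},\qquad \epsilon\lambda^2+\det E_0=\det E\ll K^2 .
\]

Suppose that $\det E_0\ne0$. For given $q$ and $\lambda$, the divisor bound leaves $\ll x^\varepsilon K^C$ choices of $E_0$, and $\lambda_0=|\det E_0|^{1/2}\ge(1+|\lambda|)K^{-C}$. Up to sign, the coefficient of $\xi^2$ is $U(\lambda\pm\lambda_0\,T(2\vartheta-\vartheta_0))$, where $T$ is $\cos$, $\cosh$ or $\sinh$. It is $O(K)$ on a set of $s$ of measure $\ll(KU/\lambda_0)^{1/2}$. Summing over $q$, $\lambda$ and $E_0$ gives a total measure $\ll x^\varepsilon K^CUL^{-1/4}$.

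If $\det E_0=0$, then we are on the hyperbola and $|\lambda|\ll K$. By symmetry we may suppose that $B=0$ and $A\ne0$. The condition on the coefficient of $\xi^2$ reads
\[
\lambda-Ae^{2\vartheta}/(2q)\ll K/U .
\]
Since $e^{2\vartheta}\gg\sigma^4/U$, this forces $|A|\ll q|\lambda|U\sigma^{-4}$, and each $A$ accounts for a set of $s$ of measure $\ll K/|\lambda|$. The total measure is $\ll K^CU\sigma^{-4}$. This proves the lemma.

\subsection{Applying the large values estimate}

By Lemma \ref{most}, \eqref{moment} and the Cauchy--Schwarz inequality,
\[
\int\mathcal D_{l_1}(z_s)\,ds\ll x^\varepsilon U/V .
\]
Let $\mathcal E$ be the set of $s$ for which $z_s$ satisfies the inequality of Proposition \ref{large}. By that proposition, there are at most $J^{1/10}$ states such that every $z_s$ with $s\in\mathcal E$ is $J$-close to one of them.

Fix one of these states and a non-zero vector $h\ll1$ of its lattice. Both $u_t$ and $N$ preserve the $\xi$-coordinates of vectors. So by \eqref{shear}, every state which is $J$-close to it has a non-zero lattice vector $h'\ll1$ with $h'_\xi=h_\xi+O(\sigma^C/J)$. Lemma \ref{vectors} now gives
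\[
|\mathcal E|\ll J^{1/10}x^\varepsilon U\sigma^C/J\ll UJ^{-1/2}.
\]
Using \eqref{size} and \eqref{moment} on $\mathcal E$, we conclude that
\[
\int|I_J(z_s)|\,ds\ll x^\varepsilon U\bigl(V^{-1}+J^{-1/4}\bigr)\ll\eta U .
\]
In view of \eqref{integral}, this proves Proposition \ref{leading} for $f=r$.

\subsection{The ends of the hyperbola}\label{ends}

Let $f=d$ and $k=1$. We have to bound the terms $n=ab$ of \eqref{smooth} with $a\le U\sigma^2$.

By Dirichlet's theorem and our hypothesis, $\alpha$ lies within $q^{-2}$ of a reduced fraction with denominator $x^\kappa<q\le Ux^{-\kappa}$. By partial summation over $b$ and \cite[Lemma 2.2]{Vaughan}, the terms with $a\le U/\sigma$ contribute
\[
\ll\eta^{-1}\sum_{a\le U/\sigma}\min\Bigl(\frac Ua,\frac1{\zn{a\alpha}}\Bigr)
\ll\eta^{-1}x^\varepsilon\Bigl(\frac Uq+\frac U\sigma+q\Bigr)\ll\eta U .
\]

For $U/\sigma<a\le U\sigma^2$ we apply Poisson summation in $b$. Up to a unimodular factor, this gives
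\[
\sum_a\sum_{m\in\mathbb Z}\frac Ua\,\widehat\psi\Bigl(U\Bigl(\frac ma-\alpha\Bigr)\Bigr)\,e\Bigl(-\frac{xm}a\Bigr).
\]
The terms with $|m/a-\alpha|>\sigma/U$ are negligible, and at most $\sigma^CU$ pairs remain. Choose coprime $p_0$, $q_0$ with $1\le q_0\le U^{1/2}$ and $|q_0\alpha-p_0|\le U^{-1/2}$. Put $\ell=mq_0-ap_0$, so that $|\ell|\le\sigma^CU^{1/2}$.

The pairs with $\ell=0$ have $q_0\mid a$ and $m/a=p_0/q_0$. If there are any, then the hypothesis forces $q_0\ge x^\kappa/\sigma$, so they contribute $\ll\sigma Ux^{\varepsilon-\kappa}$.

For the other pairs we average over the shifts $(a,m)\mapsto(a+jq_0,m+jp_0)$ with $1\le j\le M=U^{9/20}$. These preserve $\ell$, and the changes in the weights and in the range of $a$ cost $O(\sigma^CU^{19/20})$. Up to a constant, the phase is $-x\ell/(q_0(a+jq_0))$. Its $i$-th derivative in $j$ has size
\[
\lambda_i=x\,|\ell|\,q_0^{\,i-1}a^{-i-1}.
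\]
Here $\sigma^{-C}\le\lambda_2\le\sigma^CU$ and $\sigma^{-C}U^{-1}\le\lambda_{i+1}/\lambda_i\le\sigma^CU^{-1/2}$. Hence some $3\le i\le5$ has $U^{-6/5}\le\lambda_i\le U^{-1/10}$. By Theorem \ref{vdc}, the sum over $j$ is $\ll MU^{-c}$ with an absolute $c>0$. These pairs contribute $\ll\sigma^CU^{1-c}\ll\eta U$, and Proposition \ref{leading} is proved.

\subsection{Lowering the degree}

For $k=1$, Theorem \ref{inverse} is Proposition \ref{leading}. Let $k\ge2$, and suppose that the theorem holds in degree $k-1$ with the parameters $\kappa/2$ and $\delta'$. Put $\kappa'=\min(\kappa/2,\delta'/4,1/200)$. If $\delta$ is small enough, then Proposition \ref{leading} gives $\alpha_k=a/q+\beta$ with $q\le x^{\kappa'}$ and $|\beta|U^k\le x^{\kappa'}$.

Expand $e(a(n-x)^k/q)$ in additive characters modulo $q$, and remove $e(\beta(n-x)^k)$ by partial summation. We find a sum of length at most $H$, with a phase
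\[
\sum_{j<k}\alpha_j(n-x)^j+\frac{b(n-x)}q\qquad(b\in\mathbb Z),
\]
whose modulus is $\gg x^{1/3-\delta-2\kappa'}$. For small $\delta$ this exceeds $x^{1/3-\delta'}$. The induction hypothesis supplies a denominator $q'\le x^{\kappa/2}$, and $qq'$ has the required properties.

\section{Proof of Theorem \ref{main} and Corollary \ref{threeap}}

By splitting the interval, it is enough to prove that
\begin{equation}\label{goal}
\sum_{x<n\le x+H}\bigl(f(n)-f_D(n)\bigr)\,e(P(n))\ll Ux^{-2\delta}
\end{equation}
for integers $x$, for $H\le U$ and for $D\asymp x^c$. Here $P$ is linear if $f=d$. Fix $\kappa=10^{-4}$. We choose first $c$ and then $\delta$ sufficiently small.

If the sums with $f$ and with $f_D$ are both at most $Ux^{-2\delta}$ in modulus, we are done. Otherwise there is $q\le x^\kappa$ with $\zn{q\alpha_j}\le x^\kappa U^{-j}$ for all $j\ge1$. For the sum with $f$ this is Theorem \ref{inverse}. For the sum with $f_D$ it follows from Theorem \ref{weyl}, applied to one of the at most $D^2$ characters which make up $f_D$.

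Thus $e(P(n))$ is the product of a unimodular function $F(n)$ of period $q$ and a unimodular function of total variation $O(x^\kappa)$. Split the range into $O(x^{2\kappa})$ intervals $\mathcal I$, and replace the second factor by a constant on each. Since
\begin{equation}\label{meansq}
\sum_{x<n\le x+H}|f_D(n)|^2\ll(H+D^2)\,x^\varepsilon
\end{equation}
by the large sieve, this costs $O(Ux^{\varepsilon-\kappa})$.

Write $F(n)=\sum\widehat F(a/q')\,e(an/q')$, where the sum is over the reduced fractions with $q'\mid q$. By Theorem \ref{rational} and the definition of $f_D$, the main terms of $\sum_{n\in\mathcal I}f(n)e(an/q')$ and $\sum_{n\in\mathcal I}f_D(n)e(an/q')$ cancel when $q'\le D$. When $q'>D$, the first is $\ll|\mathcal I|x^\varepsilon/q'$ and the second is absent. All the error terms are $O(q^2x^{33/100})$. By the Cauchy--Schwarz inequality and Parseval's identity,
\[
\sum_{\substack{q'\mid q\\ q'>D}}\ \sum_a\frac{|\widehat F(a/q')|}{q'}
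\le\Bigl(\sum_{\substack{q'\mid q\\ q'>D}}\frac1{q'}\Bigr)^{1/2}\ll x^\varepsilon D^{-1/2}.
\]
The left side of \eqref{goal} is therefore
\[
\ll Ux^\varepsilon\bigl(D^{-1/2}+x^{-\kappa}\bigr)+x^{33/100+5\kappa},
\]
and Theorem \ref{main} follows.

For Corollary \ref{threeap}, write both counts as integrals of products of three linear exponential sums, and replace $f$ by $f_D$ in one factor at a time. Bound the factor with $f-f_D$ by Theorem \ref{main}, and the other two by Parseval's identity, the divisor bound and \eqref{meansq}.

\end{document}
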